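\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vs}{\varsigma}
\newcommand{\tw}{H_{\mathrm{tw}}}
\newcommand{\imp}{H_{\mathrm{imp}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Integral formulas for the Anderson impurity model\\ at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free energy of the Anderson impurity model in the wide band limit is given by the thermodynamic Bethe ansatz, for every temperature, repulsion, level position and magnetic field. We also compute the ground state energy and the spin susceptibility of the symmetric model, which gives the Kondo temperature with its exact prefactor.
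\end{abstract}

\section{Introduction}

We study the thermodynamics of one interacting electron level coupled to a wide band of free electrons. We express its free energy as a single integral of the solution of a system of nonlinear integral equations, and we then take the temperature to zero.

The model was introduced by Anderson \cite{Anderson} and is the basic microscopic model of the Kondo effect; see \cite{Hewson}. At strong repulsion its spin is screened below an exponentially small scale, the Kondo temperature, which was studied by perturbative and numerical methods in \cite{Haldane,KWW}. Wiegmann \cite{Wiegmann} found that the coordinate Bethe ansatz applies. The ground state energy was computed by Kawakami and Okiji \cite{KO}, and the thermodynamic Bethe ansatz (TBA) equations were derived in \cite{FTW,OK}. These formulas and their consequences are reviewed in \cite{TW}.

The derivations are not proofs. They assume that the Bethe states are complete and that their roots are arranged in strings. They also regularize the Dirac sea by a cutoff on the Bethe roots, which is assumed to be equivalent to a cutoff on the band. The results agree with the low orders of perturbation theory \cite{Yamada,ZH}, but as far as we know they have not been proved for any positive repulsion. Among related rigorous results, the TBA is known for the repulsive Bose gas, which has no strings \cite{DLP}; the XXZ chain was treated at high temperature in \cite{GGKS}; and the Kondo effect was established for a hierarchical model in \cite{BGJ}. See \cite{Gohmann} for a survey of Bethe ansatz thermodynamics and its status.

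One step of our proof, locating zeros at strong twist, draws on the work of Liu, Saenz and Wang \cite{LSW} on exclusion processes on a ring. They keep track of winding numbers, which puts a twist into the Bethe equations. When the twist is strong the roots can be located perturbatively, and completeness is never needed. For us the ring is the circle of imaginary time. The two fugacities of the impurity weigh the windings of electrons around this circle, and they supply the twist. The Bethe equations are encoded in a three term recurrence. Without a twist this recurrence is degenerate at infinity. With a strong twist it is contracting, and at high temperature this lets us locate all the zeros that matter. We then reach the remaining parameters, including the untwisted symmetric model, by analytic continuation.

The recurrence comes from functional relations between impurity partition functions. The idea of obtaining the TBA from such relations is due to \cite{KP,BLZ}, and it was applied to Kondo models in \cite{FLS,GLW}. The algebra behind our relations is that of the Hubbard chain \cite{Beisert}. In particular, the Wronskian form in Section \ref{sec:higher} is the analogue of the one that Cavagli\`a, Cornagliotto, Mattelliano and Tateo \cite{CCMT} derived from the Hubbard TBA. We go in the opposite direction: we prove the relations from the Hamiltonian, and we prove the absence of zeros that is usually assumed.

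\subsection{Description of the model}

Let $d_\uparrow,d_\downarrow$ be fermion annihilation operators and $n_\sigma=d_\sigma^\dagger d_\sigma$. The impurity Hamiltonian is
\begin{equation}
\imp=U(n_\uparrow-\tfrac12)(n_\downarrow-\tfrac12)-\mu(n_\uparrow+n_\downarrow-1)-h(n_\uparrow-n_\downarrow).
\end{equation}
Thus $h$ is the magnetic field, the level position is $\epsilon_d=-U/2-\mu$, and $\mu=0$ is the symmetric model. A \emph{bath} is a finite set of real energies $e_j$ and real couplings $V_j$. It defines
\begin{equation}
H=\imp+\sum_{j,\sigma}\Big(e_jc^\dagger_{j\sigma}c_{j\sigma}+V_j(c^\dagger_{j\sigma}d_\sigma+d^\dagger_\sigma c_{j\sigma})\Big),
\qquad \Sigma(\omega)=\sum_j\frac{V_j^2}{i\omega-e_j}.
\end{equation}
Fix $\beta,\Delta>0$. The \emph{wide band limit} is the limit along any sequence of baths for which, on the frequencies $\omega\in\pi(2\mathbb Z+1)/\beta$, the functions $\Sigma$ are uniformly bounded and converge pointwise to $-i\Delta\sgn\omega$. Fine discretizations of a flat band whose width tends to infinity are an example. We study
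\begin{equation}\label{eq:defZ}
\cZ=\lim\frac{\Tr e^{-\beta H}}{\Tr e^{-\beta(H-\imp)}}.
\end{equation}
By Lemma \ref{lem:basic}, the limit exists and does not depend on the sequence. The transformation $d_\downarrow\leftrightarrow d_\downarrow^\dagger$ replaces $(U,h,\mu)$ by $(-U,\mu,h)$, so we take $U>0$.

\subsection{Statement of results}

Let $w=U\Delta$. For $x\in\R$ and $n\ge1$ we set
\begin{equation}
s(x)=\frac1{4w\cosh(\pi x/2w)},\quad a_n(x)=\frac1\pi\frac{nw}{x^2+n^2w^2},\quad R=s*a_1,\quad \xi(x)=\sqrt{\max(x,0)},
\end{equation}
and we let $a_0$ be the delta function. The kernels $s$ and $R$ have mass $1/2$, and $s*(a_{n-1}+a_{n+1})=a_n$. For $t\ge0$, let $\cC(t)$ be the class of sequences $(y_n)_{n\ge1}$ of real continuous functions such that
\begin{equation}
|y_n(x)-nt|\le \varepsilon_nn+C|x|^{2/3}\quad\text{for some $C$ and some $\varepsilon_n\to0$.}
\end{equation}
The TBA equations for $u\in\cC(\beta|h|)$, $v\in\cC(\beta|\mu|)$ and a function $g$ are
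\begin{equation}\label{eq:TBA}
\begin{aligned}
u_n&=s*\log\big(e^{u_{n-1}+u_{n+1}}+e^{-a_n*g}\big), && n\ge1,\quad u_0=0,\\
v_n&=s*\log\big(e^{v_{n-1}+v_{n+1}}+e^{a_n*(2\beta\xi-g)}\big), && n\ge1,\quad v_0=0,\\
g&=\log\frac{1+e^{u_1-v_1+\beta\xi}}{1+e^{u_1-v_1-\beta\xi}}.
\end{aligned}
\end{equation}
Finally, let $\rho(k)=\dfrac1\pi\dfrac{\Delta}{(k+U/2)^2+\Delta^2}$.

\begin{maintheorem}\label{thm:main}
For all $U,\Delta,\beta>0$ and $h,\mu\in\R$, the system \eqref{eq:TBA} has a unique solution, and
\begin{equation}\label{eq:main}
\log\cZ=-\frac{\beta U}4+\int_\R\rho(k)\log\frac{e^{v_1(k^2)}+e^{u_1(k^2)-\beta k}}{4\cosh^2\big(\beta(k+U/2)/2\big)}\,dk .
\end{equation}
The logarithm in the integrand is a bounded function of $k$.
\end{maintheorem}

\begin{rem}
To obtain the familiar form of the equations, put
\[
\eta_n=e^{u_{n-1}+u_{n+1}+a_n*g},\qquad \eta'_n=e^{v_{n-1}+v_{n+1}-a_n*(2\beta\xi-g)},\qquad \zeta(k)=e^{\beta k+v_1(k^2)-u_1(k^2)},
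\]
and $\eta_0=\eta_0'=0$. Then \eqref{eq:TBA} gives
\begin{align*}
\log\eta_n&=s*\log[(1+\eta_{n-1})(1+\eta_{n+1})]-\delta_{n1}\int_\R 2k\,s(\cdot-k^2)\log(1+1/\zeta(k))\,dk,\\
\log\eta'_n&=s*\log[(1+\eta'_{n-1})(1+\eta'_{n+1})]-\delta_{n1}\int_\R 2k\,s(\cdot-k^2)\log(1+\zeta(k))\,dk,\\
\log\zeta(k)&=\beta k+\Big(2\beta R*\xi+s*\log\frac{1+\eta_1'}{1+\eta_1}\Big)(k^2).
\end{align*}
These are the equations of \cite{FTW,OK,TW}, with rapidity $x/(2U\Delta)$ and with $k$ measured from $\epsilon_d+U/2$.
\end{rem}

Our second result concerns zero temperature. Let
\begin{equation}\label{eq:m}
m(x)=\frac1{2w}\int_0^\infty\frac{\sqrt y\,dy}{\sinh(\pi(x+y)/2w)},\qquad x\ge0.
\end{equation}

\begin{maintheorem}\label{thm:zero}
Let $U,\Delta>0$ and $\mu=0$. The limit $E(h)=-\lim_{\beta\to\infty}\beta^{-1}\log\cZ$ exists, and
\begin{equation}\label{eq:E0}
E(0)=\frac U4-\int_\R\rho(k)\big(|k|+m(k^2)-|k+U/2|\big)\,dk.
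\end{equation}
As $h\to0$ we have $E(h)=E(0)-\frac12\chi h^2+o(h^2)$, where
\begin{equation}\label{eq:chi}
\chi=\sqrt{\frac2{U\Delta}}\left[\exp\Big(\frac{\pi U}{8\Delta}-\frac{\pi\Delta}{2U}\Big)+\frac1\pi\int_\R\frac{(\Delta+l)\,e^{-\pi l^2/(2U\Delta)}}{(\Delta+l)^2+U^2/4}\,dl\right].
\end{equation}
In particular,
\begin{equation}\label{eq:TK}
\Big|\chi-\frac1{T_K}\Big|\le\frac2{\pi U},\qquad\text{where}\quad T_K=\sqrt{\frac{U\Delta}2}\exp\Big(-\frac{\pi U}{8\Delta}+\frac{\pi\Delta}{2U}\Big).
\end{equation}
\end{maintheorem}

\begin{rem}
The scale $T_K$ is the Kondo temperature predicted by the Bethe ansatz \cite{TW,Hewson}. In the opposite regime of small $\lambda=U/(\pi\Delta)$, the formulas give
\[
\chi=\frac2{\pi\Delta}\Big(1+\lambda+\Big(3-\frac{\pi^2}4\Big)\lambda^2+\dotsb\Big),\qquad
E(0)=-\pi\Delta\Big(\frac14-\frac{7\zeta(3)}{4\pi^2}\Big)\lambda^2+\dotsb,
\]
in agreement with \cite{Yamada}. Both theorems concern the wide band limit, which is taken before $\beta\to\infty$. We do not prove the string hypothesis, and we do not use it.
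\end{rem}

\subsection{Outline}

In Section \ref{sec:ring} we define partition functions for a larger family of impurities, with complex parameters, and show that they multiply when two impurities are placed in series. In Section \ref{sec:rel} we deduce the functional relations. In Section \ref{sec:TBA} we study the system \eqref{eq:TBA} on its own. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:zero} in Section \ref{sec:zero}. Appendix \ref{sec:app} contains the convergence estimates.

\section{Impurities on the thermal ring}\label{sec:ring}

The quantity $\cZ$ depends only on $\beta U,\beta\Delta,\beta h,\beta\mu$, and the substitution $x\mapsto\beta^2x$ shows the same for the right side of \eqref{eq:main}. We therefore set $\beta=1$, except in Sections \ref{sec:TBA}, \ref{sec:end} and \ref{sec:zero}.

\subsection{Partition functions}

Let $\Omega=\pi(2\mathbb Z+1)$ and $\Omega_M=\{\omega\in\Omega:|\omega|<2\pi M\}$. A Gaussian Grassmann field $\psi$ has \emph{covariance} $c$ if
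\[
\E\,\psi_\sigma(\tau)\bar\psi_{\sigma'}(\tau')=-\delta_{\sigma\sigma'}\sum_{\omega\in\Omega}c_\sigma(\omega)e^{-i\omega(\tau-\tau')}.
\]
We refer to \cite{Salmhofer} for Grassmann integration and Wick's theorem.

An \emph{impurity} is a finite dimensional $\mathbb Z_2$-graded space $V$ with an even operator $H$ and odd operators $L_\sigma,\bar L_\sigma$. Let $\eta$ have covariance $-i\sgn\omega$ on $\Omega_M$ and zero elsewhere. With $\mathcal T$ denoting time ordering, we set
\begin{equation}
Z_M(V)=\E\Tr\mathcal T\exp\Big(-\int_0^1\Big[H+\sum_\sigma(\bar\eta_\sigma L_\sigma+\bar L_\sigma\eta_\sigma)\Big]d\tau\Big).
\end{equation}
Expanding in $\eta$ gives a finite sum of integrals of traces of words in $e^{-\tau H},L_\sigma,\bar L_\sigma$, with weights that do not depend on $V$. Hence $Z_M$ is an isomorphism invariant, and
\begin{equation}\label{eq:add}
Z_M(V)=Z_M(V')+Z_M(V/V')
\end{equation}
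whenever $V'$ is a graded subspace invariant under these operators. In all our examples $L_\sigma\bar L_\sigma+\bar L_\sigma L_\sigma$ is a scalar $\Delta$, and we put $Z(V)=\lim_{M\to\infty}M^{-2\Delta/\pi}Z_M(V)$.

We need three impurities. They depend on $p,q\in\C$ through
\begin{equation}
U=p-q,\qquad \Delta=\frac{p+q}{2i},\qquad\text{so that}\quad p^2-q^2=2iU\Delta .
\end{equation}
Each has $L_\sigma=\sqrt\Delta\,d_\sigma$ and $\bar L_\sigma=\sqrt\Delta\,d^\dagger_\sigma$. Write $d_\uparrow=(\gamma_1+i\gamma_2)/2$ and $d_\downarrow=(\gamma_3+i\gamma_4)/2$ in terms of Majorana operators, and let $\gamma_5=-\gamma_1\gamma_2\gamma_3\gamma_4=(-1)^{n_\uparrow+n_\downarrow}$. Put $\mu_\uparrow=\mu+h$ and $\mu_\downarrow=\mu-h$. The \emph{twist} $\tw$ is the sum of $-\sum_\sigma\mu_\sigma(n_\sigma-\frac12)$ over all the sites present.

The \emph{Anderson impurity} $V(p,q)$ is the Fock space of one site, with
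\[
H=\imp=\tw+\tfrac U4\gamma_5 .
\]
For the other two we add a second site with Majorana operators $\lambda_i$ and parity $\lambda_5$. Let $E_j$ be the sum of the monomials obtained from $\gamma_1\gamma_2\gamma_3\gamma_4$ by replacing $j$ of the factors $\gamma_i$ by the corresponding $\lambda_i$. For $\vs=\pm$, let $V_\vs(p,q)$ be the eight dimensional space $\{\lambda_5=-\vs\}$, with
\begin{equation}\label{eq:H8}
H=\tw+\tfrac U8(\gamma_5-\lambda_5-E_2).
\end{equation}
We write $Z(p,q)=Z(V(p,q))$ and $A_\vs(p,q)=Z(V_\vs(p,q))$. Let
\begin{equation}
Z_0(\Delta)=\prod_\sigma\frac{2\pi}{\Gamma\big(\frac12+\frac{\Delta+i\mu_\sigma}{2\pi}\big)\Gamma\big(\frac12+\frac{\Delta-i\mu_\sigma}{2\pi}\big)},
\end{equation}
and let $Z_{00}(\Delta)$ be its value at $h=\mu=0$.

\begin{lemma}\label{lem:basic}
The limits $Z$ and $A_\pm$ exist and are entire in $(p,q,h,\mu)$. For real $U,h,\mu$ and $\Delta>0$, the limit \eqref{eq:defZ} exists, is positive, is even in $h$ and in $\mu$, and equals $Z(p,q)/Z_{00}(\Delta)$. For real $h,\mu$ we have $\overline{Z(p,q)}=Z(-\bar q,-\bar p)$.
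\end{lemma}

The proof is in Appendix \ref{sec:app}. From now on $h$ and $\mu$ are real. We use the notation
\begin{equation}
(t,t')=\begin{cases}(h,\mu)&\text{if }\vs=+,\\(\mu,h)&\text{if }\vs=-,\end{cases}\qquad [y]=[y]_t=\frac{\sinh yt}{\sinh t},\qquad [y]_0=y.
\end{equation}

We also need $\Tr e^{-H}$. The operators $z_i=-i\lambda_i\gamma_i$ are commuting involutions, with $E_2=\gamma_5\sum_{i<j}z_iz_j$ and $\lambda_5=\gamma_5z_1z_2z_3z_4$. So on $V_\vs$ the operator $H-\tw$ has eigenvalues $-\vs U/4$, $\vs U/4$, $3\vs U/4$, with multiplicities $3,4,1$. It commutes with the spin and charge $SU(2)$ groups, under which the eigenspaces are a triplet, a product of two doublets, and a singlet. Thus, with $n=1$ for $V$ and $n=2$ for $V_\vs$,
\begin{equation}\label{eq:atomic}
e^{\vs U/4}\Tr e^{-H}=e^{\vs U/2}[n+1]+2\cosh(t')[n]+e^{-\vs U/2}[n-1].
\end{equation}

\subsection{Two impurities in series}

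Let $V_1,V_2$ be Anderson impurities with parameters $(U_a,\Delta_a)$ and modes $d_{a\sigma}$, and put $\ell_a=\sqrt{\Delta_a}$. Following the construction of cascaded systems \cite{Carmichael,Gardiner}, let $V_1\triangleright V_2$ be the two-site Fock space with $L_\sigma=\sum_a\ell_ad_{a\sigma}$, $\bar L_\sigma=\sum_a\ell_ad^\dagger_{a\sigma}$ and
\begin{equation}\label{eq:cascade}
H=\tw+\frac{U_1}4\gamma_5^{(1)}+\frac{U_2}4\gamma_5^{(2)}+i\ell_1\ell_2\sum_\sigma(d^\dagger_{1\sigma}d_{2\sigma}-d^\dagger_{2\sigma}d_{1\sigma}).
\end{equation}
The last term equals $\frac i2\ell_1\ell_2\sum_{i=1}^4\gamma_i^{(1)}\gamma_i^{(2)}$.

\begin{lemma}\label{lem:mult}
For generic parameters, $Z(V_1\triangleright V_2)=Z(V_1)Z(V_2)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:wick} with $K=0$, taking for $H_0$ the quadratic part of \eqref{eq:cascade}. The inverse covariance is
\[
G^{-1}=\begin{pmatrix}i\omega+\mu_\sigma+i\Delta_1\sgn\omega&i\ell_1\ell_2(\sgn\omega-1)\\ i\ell_1\ell_2(\sgn\omega+1)&i\omega+\mu_\sigma+i\Delta_2\sgn\omega\end{pmatrix}.
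\]
This matrix is triangular, and its diagonal entries are the inverse covariances of $V_1$ and $V_2$. Since $\Tr e^{-H_0}=16\lim_M\prod_{\sigma}\prod_{\omega\in\Omega_M}\det(G_0^{-1}/i\omega)$, the value of $Z(V_1\triangleright V_2)$ at $U_1=U_2=0$ is $Z_0(\Delta_1)Z_0(\Delta_2)$.

The remaining factor is a convergent series in $U_1,U_2$. Each coefficient is a sum of Wick pairings with covariance $G$, integrated over the positions of the vertices on the circle. Rotate all the vertices of the second impurity by $\theta$. This does not change the integral. On the other hand, $G_{12}$ is supported on $\omega<0$ and $G_{21}$ on $\omega>0$, so a line of frequency $\omega$ joining the two impurities is multiplied by $e^{-i|\omega|\theta}$. Averaging over $\theta\in[0,1]$ removes every pairing that has such a line. The other pairings factorize.
\end{proof}

\section{Functional relations}\label{sec:rel}

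Fix $w>0$ and $\vs=\pm$. We define
\begin{equation}\label{eq:T12}
\begin{aligned}
T_1(p,q)&=e^{\vs(p-q)/4}Z(p,q)&&\text{for }p^2-q^2=2iw,\\
T_2(p,q)&=e^{\vs(p-q)/4}A_\vs(p,q)&&\text{for }p^2-q^2=4iw.
\end{aligned}
\end{equation}
We prove two identities for these functions, and then use them to construct $T_n$ for all $n$.

\subsection{Two bilinear identities}

\begin{proposition}\label{prop:fusion}
For all $p,q$,
\begin{equation}\label{eq:det}
Z(p,q)Z(-p,-q)-Z(p,-q)Z(-p,q)=4\sinh p\sinh q .
\end{equation}
If $p^2-r^2=r^2-q^2=2iw$, then
\begin{equation}\label{eq:fus}
Z(p,r)Z(-r,q)=e^{-r/2}A_+(p,q)+e^{r/2}A_-(p,q).
\end{equation}
\end{proposition}

\begin{proof}
All the functions are entire, so we may take generic parameters and use Lemma \ref{lem:mult}.

For \eqref{eq:det}, consider $V(p,q)\triangleright V(-p,-q)$. Its two sites have parameters $(U,\Delta)$ and $(-U,-\Delta)$, and we take $\ell_2=i\ell_1$. The operators $\theta_i=(\gamma_i^{(1)}+i\gamma_i^{(2)})/2$ and $\partial_i=(\gamma_i^{(1)}-i\gamma_i^{(2)})/2$ identify the space with the exterior algebra $\bigoplus_{j=0}^4\Lambda^j$ of $\C^4$. The operators $L_\sigma,\bar L_\sigma$ are fixed linear combinations of the $2\ell_1\theta_i$, which raise the degree. The twist preserves the degree, vanishes on $\Lambda^0$ and $\Lambda^4$, and commutes with $\gamma_5^{(1)}$.

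The operator $\gamma_5^{(1)}=-\prod_i(\theta_i+\partial_i)$ maps $\Lambda^j$ to $\Lambda^{4-j}$, and $\gamma_5^{(2)}=(-1)^j\gamma_5^{(1)}$ on $\Lambda^j$. The last term of \eqref{eq:cascade} acts on $\Lambda^j$ as $i\Delta(2-j)$. So $\Lambda^4$ is invariant and $\Lambda^0$ is a quotient. By \eqref{eq:add}, together they contribute $2\cos2\Delta=2\cosh(p+q)$.

The remaining subquotient is $\Lambda^2\oplus(\Lambda^1\otimes\C^2)$, where $y\otimes e_1=y$ and $y\otimes e_2=\gamma_5^{(1)}y$. The operator $H-\tw$ vanishes on $\Lambda^2$ and acts on $\C^2$ by the matrix $B$ below:
\[
B=\begin{pmatrix}i\Delta&U/2\\U/2&-i\Delta\end{pmatrix},\qquad b=2\ell_1e_2 .
\]
The operator $2\ell_1\theta_i$ sends $y\otimes e$ to $\det(e,b)\,\theta_iy$, and it sends $y\in\Lambda^2$ to $(\gamma_5^{(1)}\theta_iy)\otimes b$. So the isomorphism class of the subquotient depends only on the $SL_2(\C)$ orbit of $(B,b)$. Using the basis $(Bb,b)$, we see that this orbit is determined by the scalars
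\[
B^2=U^2/4-\Delta^2=(p^2+q^2)/2,\qquad \det(Bb,b)=2U\Delta=-i(p^2-q^2).
\]
Hence $Z(p,q)Z(-p,-q)-2\cosh(p+q)$ is invariant under $q\mapsto-q$. This is \eqref{eq:det}.

For \eqref{eq:fus}, consider $V(p,r)\triangleright V(-r,q)$, and let $U=p-q$ and $\Delta=(p+q)/2i$. Then $\Delta_1+\Delta_2=\Delta$ and $U_1\Delta_1=U_2\Delta_2=w$. With $c_a=\ell_a/\sqrt\Delta$ we have $c_1^2+c_2^2=1$ and
\begin{equation}\label{eq:params}
U_1c_1^2=U_2c_2^2=U/2,\qquad U_2-U_1=-2i\Delta,\qquad U_1+U_2=U-2r.
\end{equation}
Define new Majorana operators by $\gamma_i^{(1)}=c_1\gamma_i-c_2\lambda_i$ and $\gamma_i^{(2)}=c_2\gamma_i+c_1\lambda_i$. The twist keeps its form, and $L_\sigma,\bar L_\sigma$ involve only the $\gamma_i$. With $X=\sum_{i=1}^4\gamma_i\lambda_i$,
\[
H-\tw=-\frac14\sum_{j=0}^4\Big(U_1c_1^{4-j}(-c_2)^j+U_2c_2^{4-j}c_1^j\Big)E_j+\frac i2\Delta c_1c_2X .
\]
By \eqref{eq:params}, the five coefficients in parentheses are $U/2$, $0$, $U/2$, $-2i\Delta c_1c_2$ and $-U/2-2r$. Also $E_0=-\gamma_5$, $E_3=-X\lambda_5$ and $E_4=-\lambda_5$. Therefore
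\[
H=\tw+\frac U8(\gamma_5-\lambda_5-E_2)-\frac r2\lambda_5+\frac i2\Delta c_1c_2X(1-\lambda_5).
\]
The subspace $\{\lambda_5=1\}$ is invariant, and $X$ reverses $\lambda_5$. Comparing with \eqref{eq:H8}, this subspace contributes $e^{r/2}A_-$ and the quotient contributes $e^{-r/2}A_+$.
\end{proof}

\subsection{The functions $T_n$}\label{sec:higher}

The identity \eqref{eq:det} holds with $T_1$ in place of $Z$. Using \eqref{eq:fus} for both $r$ and $-r$, we get
\begin{equation}\label{eq:fus2}
T_1(p,-r)T_1(r,q)-T_1(p,r)T_1(-r,q)=2\vs\sinh r\;T_2(p,q).
\end{equation}
Write $a\wedge b$ for the determinant of $a,b\in\C^2$, and recall the Pl\"ucker relation
\begin{equation}\label{eq:plucker}
(a\wedge c)(b\wedge d)=(a\wedge b)(c\wedge d)+(a\wedge d)(b\wedge c).
\end{equation}

Let $r_0,\dots,r_n$ be a generic chain with $r_{j-1}^2-r_j^2=2iw$. There are vectors $P(\pm r_j)\in\C^2$, unique up to $SL_2(\C)$, such that for all choices of signs
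\begin{equation}
P(r_j)\wedge P(-r_j)=2\vs\sinh r_j,\qquad P(\pm r_{j-1})\wedge P(\pm r_j)=T_1(\pm r_{j-1},\pm r_j).
\end{equation}
Indeed, the second condition determines $P(\pm r_j)$ from $P(\pm r_{j-1})$, and the first condition then propagates by \eqref{eq:det} and \eqref{eq:plucker}. We define
\begin{equation}
T_n(r_0,r_n)=P(r_0)\wedge P(r_n).
\end{equation}
For $n=2$ this agrees with \eqref{eq:T12}, by \eqref{eq:fus2} and \eqref{eq:plucker}. The value does not depend on the signs of $r_1,\dots,r_{n-1}$. So $T_n$ is a meromorphic function on the curve $p^2-q^2=2inw$, and $P(r_i)\wedge P(r_j)=T_{j-i}(r_i,r_j)$ for $i<j$. Cramer's rule gives Baxter's recurrence
\begin{equation}\label{eq:baxter}
T_1(r_j,r_{j+1})P(r_{j-1})-T_2(r_{j-1},r_{j+1})P(r_j)+T_1(r_{j-1},r_j)P(r_{j+1})=0.
\end{equation}
At a zero of a component of $P$ this reduces to the Bethe equations, which we shall not need to solve.

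Until the end of Section \ref{sec:proof}, $\sqrt z$ denotes the root in the upper half plane, with its cut along $[0,\infty)$. We write
\[
T_n(x)=T_n(\sqrt{x+inw},\sqrt{x-inw}),
\]
which is meromorphic off the two cuts $[0,\infty)\pm inw$. We define $Z(x)$ in the same way with $n=1$, and $A_\vs(x)$ with $n=2$. For $n\ge2$, \eqref{eq:plucker} gives
\begin{equation}\label{eq:hirota}
T_n(x+iw)T_n(x-iw)=T_{n+1}(x)T_{n-1}(x)+T_1(x+inw)T_1(x-inw).
\end{equation}
Finally, $\overline{T_n(x)}=T_n(\bar x)$. This follows from Lemma \ref{lem:basic} for $n=1$, from \eqref{eq:fus2} for $n=2$, and then from \eqref{eq:hirota} by induction.

\section{The integral equations}\label{sec:TBA}

We show that \eqref{eq:TBA} has a unique solution, which depends analytically on the parameters. We begin with one of the two towers of equations. For a real continuous $f=O(1+\xi)$, consider
\begin{equation}\label{eq:wing}
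y_n=s*\log\big(e^{y_{n-1}+y_{n+1}}+e^{a_n*f}\big),\qquad n\ge1,\quad y_0=0.
\end{equation}
We call $y$ a subsolution if $\le$ holds and a supersolution if $\ge$ holds. We write $f_\pm=\max(\pm f,0)$.

\begin{lemma}\label{lem:wing}
Let $t,\bar t\ge0$.
\begin{enumerate}
\item If $t\le\bar t$, every subsolution in $\cC(t)$ lies below every supersolution in $\cC(\bar t)$.
\item There is a unique solution in $\cC(t)$, and $-s*a_n*f_-\le y_n-\log[n+1]_t\le s*a_n*f_+$.
\item Its first component $W_t(f)=y_1$ satisfies $W_{\bar t}(\bar f)-W_t(f)\le R*(\bar f-f)_++(\bar t-t)_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_n$ be the positive part of the subsolution minus the supersolution. Then
\[
d_n\le s*(d_{n-1}+d_{n+1}),\qquad d_0=0,\qquad d_n(x)\le o(n)+C|x|^{2/3}.
\]
Let $S$ be a simple random walk started at $n$, and let $X$ be an independent walk whose steps have density $2s$. Stop them at the time $J$ when $S$ hits $0$ or $N$. The event $S_J=N$ has probability $n/N$, and $\E X_J^2\le CnN$. By H\"older's inequality,
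\[
d_n(x)\le\E\big[d_N(x+X_J);S_J=N\big]\le\frac nN\big(o(N)+C|x|^{2/3}\big)+C\Big(\frac nN\Big)^{2/3}(nN)^{1/3}.
\]
Letting $N\to\infty$ proves the first statement.

Suppose $y$ solves \eqref{eq:wing} and $\delta\ge0$. Since $s*a_2\le a_1$, the sequence $y_n+s*a_n*(\bar f-f)_++n\delta$ is a supersolution for $\bar f$. Likewise $y_n-s*a_n*(\bar f-f)_-$ is a subsolution for $\bar f$. For $f=0$ the sequence $\log[n+1]_t$ is a solution, because $[n+1]^2=[n][n+2]+1$. Monotone iteration between the resulting bounds gives existence. The other claims follow from the first statement.
\end{proof}

Let $C_b$ be the space of bounded continuous functions on $\R$.

\begin{proposition}\label{prop:TBA}
The system \eqref{eq:TBA} has a unique solution. The function
\begin{equation}\label{eq:Phi}
\Phi(k)=\log\big(e^{v_1(k^2)}+e^{u_1(k^2)-\beta k}\big)-\beta|k|
\end{equation}
belongs to $C_b$. As an element of $C_b$, it is continuous in $(h,\mu)\in\R^2$ and real analytic in $(\beta,h,\mu)\in(0,\infty)^3$.
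\end{proposition}

\begin{proof}
By Lemma \ref{lem:wing}, the system is a fixed point equation $g=\mathcal F(g)$, where
\[
\mathcal F(g)=\log\frac{1+e^{\varphi+\beta\xi}}{1+e^{\varphi-\beta\xi}},\qquad \varphi=W_{\beta|h|}(-g)-W_{\beta|\mu|}(2\beta\xi-g).
\]
We have $0\le\mathcal F(g)\le2\beta\xi$, and the derivative of $\mathcal F$ in $\varphi$ lies in $[0,1]$. If $g$ changes by $\delta$, each of the two terms $W$ changes by an amount between $-R*\delta_+$ and $R*\delta_-$. So $\mathcal F(g)$ changes by at most $R*|\delta|$.

The function $2R*\xi-\xi$ is bounded, since $\xi$ is $\frac12$-H\"older. For $g\ge0$ we have $u_1\le\log[2]_{\beta|h|}$, and the equation for $v_1$ gives $v_1\ge R*(2\beta\xi-g)$. Hence $\mathcal F(g)\le C+R*g$. It follows that $\mathcal F$ is a $\frac12$-contraction of the nonnegative functions in $C_b$. Iterating $g\le C+R*g$ shows that every solution is bounded. This proves existence and uniqueness.

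By Lemma \ref{lem:wing}(2), $u_1$ and $v_1-\beta\xi$ are bounded, and so is $\Phi$. Continuity in $(h,\mu)$ follows from Lemma \ref{lem:wing}(3).

For analyticity, let $t=\beta h>0$ and $t'=\beta\mu>0$, and put
\[
\hat u_n=u_n-\log[n+1]_t,\qquad \hat v_n=v_n-\log[n+1]_{t'}-2\beta s*a_n*\xi .
\]
The first equation in \eqref{eq:TBA} becomes
\begin{equation}\label{eq:hat}
\hat u_n-s*(\hat u_{n-1}+\hat u_{n+1})=s*l_n,\qquad l_n=\log\Big(1-\frac1{[n+1]^2}+\frac{e^{-a_n*g-\hat u_{n-1}-\hat u_{n+1}}}{[n+1]^2}\Big).
\end{equation}
The equation for $\hat v$ is the same with $t'$ for $t$, except that for $n=1$ the term $1-[2]^{-2}$ is multiplied by $e^{-2\beta s*\xi}$. In both towers the constant sequence $-C$ is a subsolution for large $C$, and $0$ is a supersolution. So $\hat u,\hat v\in\ell^\infty(C_b)$, and the $l_n$ decay exponentially in $n$.

For such data, the linear equation in \eqref{eq:hat} has a unique bounded solution $\hat u=\mathcal Gl$, with $\|\hat u_n\|\le\sum_j\min(n,j)\|l_j\|$. The last equation of \eqref{eq:TBA} reads
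\[
g=\log(e^{v_1-\beta\xi}+e^{u_1})-\log(e^{v_1-\beta\xi}+e^{u_1-2\beta\xi}).
\]
Thus $(\hat u,\hat v,g)$ is a fixed point of a map on $\ell^\infty(C_b)^2\times C_b$ that is holomorphic, jointly with the parameters, near the real solution.

We check that the identity minus the derivative of this map is invertible. Given a right side $z\in\ell^\infty(C_b)$ in the first component, the unknown $y=\delta\hat u-z$ must solve
\[
y_n=s*\big[(1-\theta_n)(y_{n-1}+y_{n+1})-\theta_n(a_n*\delta g+z_{n-1}+z_{n+1})\big],\qquad y_0=0,
\]
with exponentially decaying coefficients $\theta_n(x)\in(0,1]$. The proof of Lemma \ref{lem:wing} gives a unique bounded solution. The part driven by $z$ is at most $\|z\|$ in norm, and the part of $y_1$ driven by $\delta g$ lies between $-R*(\delta g)_+$ and $R*(\delta g)_-$. The same holds for $\delta\hat v$. So the remaining equation for $\delta g$ is again a $\frac12$-contraction. The analytic implicit function theorem now applies, and $\Phi$ is an analytic function of $(\hat u_1,\hat v_1)$ and the parameters.
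\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first prove the theorem when $\beta=1$, $h,\mu\in[1,2]$ and $w$ is small. In Section \ref{sec:zeros} we show that the $T_n$ have no zeros in the relevant strips. We derive the equations \eqref{eq:TBA} in Section \ref{sec:derive} and the formula \eqref{eq:main} in Section \ref{sec:free}. The restrictions on the parameters are removed in Section \ref{sec:end}.

\subsection{Absence of zeros at strong twist}\label{sec:zeros}

The function $Z_0(-ir)$ has no zeros in $\Im r>-\pi$. Let $\varpi(r)$ be its square root that is positive on the positive imaginary axis. We put
\[
\hat T_n(p,q)=\frac{T_n(p,q)}{\varpi(p)\varpi(q)},\qquad \varepsilon=w^{1/4}.
\]
For $k\ge0$, define $\theta(k)\in(-1,1)$ by
\begin{equation}\label{eq:theta}
e^{2\theta t}=\frac{\cosh(\vs k+t)+\cosh t'}{\cosh(\vs k-t)+\cosh t'}.
\end{equation}
The following estimates are proved in Appendix \ref{sec:app}. Their constants are absolute.

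\begin{lemma}\label{lem:est}
Let $h,\mu\in[1,2]$, let $w$ be small, and suppose $p^2-q^2=2inw$ with $n\in\{1,2\}$.
\begin{enumerate}
\item[\rm(i)] If $\Re(p\bar q)\ge0$ and $\Im p,\Im q>-1$, then $\hat T_n=[n]+O(\varepsilon)$. The error tends to zero uniformly as $|p|\to\infty$.
\item[\rm(ii)] If $\Re p\ge0\ge\Re q$, $\Re p^2=k^2$ with $k\ge0$, and $|\Im p^2|\le4w$, then
\[
\hat T_n=[n+\theta(k)]\,(1+O(\varepsilon)),\qquad \frac{2\vs\sinh p}{\varpi(p)\varpi(-p)}=[\theta(k)]+O(\varepsilon).
\]
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:zeros}
Let $h,\mu\in[1,2]$ and let $w$ be small enough. Then $T_1(x)$ has no zeros on its cut plane, boundary values included, and $\log T_1(x)=O(1+|x|^{2/3})$. For $n\ge2$, $T_n(x)$ has no zeros or poles in $|\Im x|\le w$, and uniformly in this strip
\begin{equation}\label{eq:growth}
\log|T_n(x)|=nt+o(n)+O(|x|^{2/3}).
\end{equation}
All the $T_n$ are positive on $\R$.
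\end{proposition}

\begin{proof}
For $T_1(x)$, case (ii) of Lemma \ref{lem:est} applies between the two cuts and case (i) applies elsewhere. With Stirling's formula this proves the claims about $T_1$. The same lemma covers $T_2$.

Let $n\ge3$ and let $x$ be a generic point of the strip. Put $r_j=\sqrt{x+i(n-2j)w}$ and $P_j=P(r_j)/\varpi(r_j)$. Choose $i_0$ with $1\le i_0\le n-2$ and $\Im r_{i_0}^2\ge0\ge\Im r_{i_0+1}^2$. We call $a,b,c,d$ the four points $r_{i_0-1},r_{i_0},r_{i_0+1},r_{i_0+2}$.

\emph{The two ends of the chain.} Pairs among $r_0,\dots,r_{i_0}$ fall under case (i). So for $1\le j\le i_0-1$, \eqref{eq:baxter} reads
\[
P_{j-1}=([2]+O(\varepsilon))P_j-(1+O(\varepsilon))P_{j+1}.
\]
Write $P_0=\Pi_j(P_j-\zeta_jP_{j+1})$, with $\Pi_0=1$ and $\zeta_0=0$. Then
\begin{equation}\label{eq:riccati}
\zeta_{j}=\frac{1+O(\varepsilon)}{[2]+O(\varepsilon)-\zeta_{j-1}},\qquad \frac{\Pi_{j}}{\Pi_{j-1}}=[2]+O(\varepsilon)-\zeta_{j-1}.
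\end{equation}
Here we use the twist. Since $[2]=2\cosh t>3$, the first map is a contraction of the disc $|\zeta|\le\frac12$, with constant at most $\frac15$. Hence
\[
P_0=\Pi\,(P_{i_0-1}-\zeta P_{i_0}),\qquad P_n=\Pi'\,(P_{i_0+2}-\zeta'P_{i_0+1}),\qquad |\zeta|,|\zeta'|\le\tfrac12,
\]
where the second formula comes from the same argument at the other end.

Without the errors, the fixed point of \eqref{eq:riccati} is $e^{-t}$ and the corresponding ratio is $e^t$. The errors tend to zero as $|r_j|\to\infty$, and $|r_j|^2\ge(|n-2j|-1)w$. So for each $\delta>0$, the number of ratios that differ from $e^t$ by more than $\delta$ is bounded uniformly in $x$ and $n$. Therefore $\log|\Pi\Pi'|=nt+o(n)$.

\emph{The middle of the chain.} If $\Re x>0$, put $k=\sqrt{\Re x}$ and $\theta=\theta(k)$. Then the pairs $(b,c)$, $(a,c)$, $(b,d)$ and $(a,-b)$ fall under case (ii), and $(-b,d)$ falls under case (i). If $\Re x\le0$, all pairs in the chain fall under case (i), and we put $k=\theta=0$. We claim that
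\begin{equation}\label{eq:T3}
\hat T_3(a,d)=[3+\theta]+O(\varepsilon).
\end{equation}
For $k\le1$, we use the Pl\"ucker relation
\[
\hat T_1(b,c)\hat T_3(a,d)=\hat T_2(a,c)\hat T_2(b,d)-\hat T_1(a,b)\hat T_1(c,d).
\]
Here $[1+\theta]$ is bounded below and $[2+\theta]^2-1=[1+\theta][3+\theta]$. For $k>1$, we use instead
\[
\frac{2\vs\sinh b}{\varpi(b)\varpi(-b)}\,\hat T_3(a,d)=\hat T_1(a,-b)\hat T_2(b,d)-\hat T_1(a,b)\hat T_2(-b,d).
\]
Here $|[\theta]|$ is bounded below and $[1+\theta][2+\theta]-[2]=[\theta][3+\theta]$. This proves \eqref{eq:T3}.

Combining the two parts, we obtain
\[
\frac{\hat T_n(x)}{\Pi\Pi'}=[3+\theta]-(\zeta+\zeta')[2+\theta]+\zeta\zeta'[1+\theta]+O(\varepsilon).
\]
We have $0\le[1+\theta]\le[2+\theta]$, $[2+\theta]\ge1$ and $[3+\theta]\ge e^t[2+\theta]$. So the right side is bounded, and its modulus is at least $e-\frac54-O(\varepsilon)\ge1$. Since $T_n$ is meromorphic, these two-sided bounds at generic points exclude zeros and poles. Together with Stirling's formula for $\varpi$, they give \eqref{eq:growth}.

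Finally, $T_n$ is real on $\R$. As $x\to-\infty$ all the errors vanish, so $\hat T_n\to[n]>0$, while $\varpi(r_0)\varpi(r_n)=|\varpi(r_0)|^2$. Hence $T_n>0$ on $\R$.
\end{proof}

\subsection{Derivation of the equations}\label{sec:derive}

We use two Poisson formulas. Let $F$ be harmonic, continuous up to the boundary, and $O(1+|x|^{3/4})$. For real $x$, in the strip $|\Im x|<w$ and in the upper half plane respectively,
\begin{equation}\label{eq:poisson}
F(x)=s*\big(F(\cdot+iw)+F(\cdot-iw)\big)(x),\qquad F(x+inw)=(a_n*F)(x).
\end{equation}
Let $\kappa=\log T_1$ on $\R$, and put
\[
y_n=\log T_{n+1}-a_n*\kappa,\qquad n\ge0.
\]
By Proposition \ref{prop:zeros}, $y_0=0$ and $y\in\cC(t)$. Apply the first formula to $\log|T_{n+1}|$ and use \eqref{eq:hirota}. For $n\ge1$ this gives
\[
y_n=s*\log\Big(e^{y_{n-1}+y_{n+1}}+|T_1(\cdot+i(n+1)w)|^2e^{-(a_{n-1}+a_{n+1})*\kappa}\Big).
\]
Now apply \eqref{eq:poisson} to $\log|T_1|$, above the line $\Im x=w$ and inside the strip. We get
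\begin{align*}
\log|T_1(\cdot+i(n+1)w)|&=a_n*\log|T_1(\cdot+iw+i0)|,\\
(a_{n-1}+a_{n+1})*\kappa&=2a_n*\log|T_1(\cdot+iw-i0)|.
\end{align*}
So $y$ solves \eqref{eq:wing} with
\[
f(x)=2\log\left|\frac{T_1(x+iw+i0)}{T_1(x+iw-i0)}\right|,
\]
which vanishes for $x\le0$.

Denote $y$ by $u$ when $\vs=+$ and by $v$ when $\vs=-$. Since $\sqrt{x+inw}-\sqrt{x-inw}=2(a_n*\xi)(x)$, the exponential factors in \eqref{eq:T12} cancel in $y_1$. Thus
\begin{equation}\label{eq:u1v1}
u_1=\log A_+-a_1*\log Z,\qquad v_1=\log A_--a_1*\log Z.
\end{equation}
For real $r$ and $p=\sqrt{r^2+2iw}$, Lemma \ref{lem:basic} and \eqref{eq:fus} give
\begin{equation}\label{eq:cut}
|Z(p,r)|^2=Z(p,r)Z(-r,-\bar p)=e^{-r/2}A_+(r^2)+e^{r/2}A_-(r^2).
\end{equation}
The two sides of the cut correspond to $r=\pm\xi(x)$. Hence
\[
f=\log\frac{e^{-\xi/2}A_++e^{\xi/2}A_-}{e^{\xi/2}A_++e^{-\xi/2}A_-}-\vs\xi=(1-\vs)\xi-g,
\]
where $g$ is given by the last line of \eqref{eq:TBA}. So $(u,v,g)$ is the solution of \eqref{eq:TBA}.

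\subsection{The free energy}\label{sec:free}

By Proposition \ref{prop:zeros}, $\log Z(x)$ is holomorphic and $O(1+|x|^{2/3})$ off the two cuts. Cauchy's formula with one subtraction gives
\[
\log Z(x)=F_1(x-iw)+F_2(x+iw),
\]
with $F_1,F_2$ holomorphic off $[0,\infty)$. After symmetrizing, we may assume that $F_2(z)=\overline{F_1(\bar z)}$. At distance at least $w$ from the cut, the Cauchy integrals are $O(1+|z|^{3/4})$. Writing $F_1=\log Z-F_2$ shows that this bound also holds near the cut, and that $F_1$ has continuous boundary values there.

Let $\psi(q)=2\Re F_1(q^2)$ for $\Im q>0$. This function is harmonic and $O(1+|q|^{3/2})$. For real $x$,
\[
\log Z(x)=\psi(\sqrt{x-iw}),\qquad (a_1*\log Z)(x)=2\Re F_1(x-2iw).
\]
So the logarithm of the left side of \eqref{eq:cut} equals $\psi(r)+(a_1*\log Z)(r^2)$. By \eqref{eq:u1v1} and \eqref{eq:Phi},
\[
\psi(r)=r/2+|r|+\Phi(r),\qquad r\in\R.
\]

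Fix $U,\Delta>0$ with $U\Delta=w$, and consider
\[
\psi_0(q)=\psi(q)-\tfrac12\Re q-\log\big|Z_{00}\big(-i(q+U/2)\big)\big|.
\]
It is harmonic and $O(1+|q|^{3/2})$. Since $|Z_{00}(-ik)|=4\cosh^2(k/2)$, its boundary value is the logarithm in \eqref{eq:main}, which is bounded. Therefore $\psi_0$ is the Poisson integral of this boundary value plus a term $c\Im q$.

To find $c$, let $q=\sqrt{x-iw}$ with $x\to-\infty$. Lemma \ref{lem:est}(i) and Stirling's formula give $\psi_0(q)=O(\log|q|)$, so $c=0$.

Now take $x=U^2/4-\Delta^2$, for which $q=-U/2+i\Delta$. The Poisson kernel at this point is $\rho$, and $\psi_0(q)=\log\cZ+U/4$ by Lemma \ref{lem:basic}. This is \eqref{eq:main}.

\subsection{Removing the twist}\label{sec:end}

Fix $U,\Delta>0$. By scaling, we have proved \eqref{eq:main} on the open set where $\beta h,\beta\mu\in(1,2)$ and $\beta$ is small. By Lemma \ref{lem:basic} and Proposition \ref{prop:TBA}, both sides are real analytic in $(\beta,h,\mu)\in(0,\infty)^3$, so they agree on all of this set. Both sides are also continuous and even in $h$ and in $\mu$. This proves Theorem \ref{thm:main}. \qed

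\section{Proof of Theorem \ref{thm:zero}}\label{sec:zero}

We first take the limit $\beta\to\infty$, and then the limit $h\to0$. In this section square roots take their principal values. We put $\alpha=\pi/2w$, and we may assume $h\ge0$.

\subsection{The zero temperature limit}

The function $1/z-\alpha/\sinh\alpha z$ is holomorphic in $|\Im z|\le w$, and its second term is purely imaginary on the boundary. So \eqref{eq:poisson} gives, for $X>0$,
\begin{equation}\label{eq:sinh}
\frac1X-2\Big(s*\Re\frac1{\cdot+iw}\Big)(X)=\frac\alpha{\sinh\alpha X}.
\end{equation}
We combine this with
\[
(a_1*\xi)(x)=\Re\sqrt{x+iw},\qquad \sqrt z=\frac1\pi\int_0^\infty\sqrt y\Big(\frac1y-\frac1{z+y}\Big)dy .
\]
It follows that $2R*\xi-\xi=m$ on $[0,\infty)$. We use this formula to extend $m$ to $\R$.

The sequence $n\beta h$ is a subsolution of the equation for $u$, and $0\le g\le2\beta\xi$. Hence Lemma \ref{lem:wing} gives
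\[
0\le u_1-\beta h\le\log2,\qquad 0\le v_1-R*(2\beta\xi-g)\le\log2 .
\]
So, up to a uniform error $O(1/\beta)$, the function $g/\beta$ solves
\begin{equation}\label{eq:varrho}
\varrho=\min\big(2\xi,\,(h-m+R*\varrho)_+\big).
\end{equation}
The right side is a $\frac12$-contraction of $C_b$. Hence $g/\beta$ converges uniformly to the unique bounded solution $\varrho$. By \eqref{eq:main}, the limit $E(h)$ exists and
\begin{equation}\label{eq:Eh}
E(h)=\frac U4-\int\rho(k)\Big[|k|+m-R*\varrho+\big(h-m+R*\varrho-|k|-k\big)_+-|k+U/2|\Big]dk,
\end{equation}
where $m$ and $R*\varrho$ are evaluated at $k^2$. For $h=0$ we have $\varrho=0$, because $m\ge0$. This proves \eqref{eq:E0}.

\subsection{The susceptibility}

On $[0,\infty)$ the function $m$ is positive and decreasing. Let $0<2h<\min(1,m(1))$, and consider the equation
\[
\varrho=\big(h-m(\max(\cdot,1))+R*\varrho\big)_+ .
\]
Iteration from zero shows that its solution is nondecreasing and Lipschitz, with $0\le\varrho\le2h$ and $\varrho(+\infty)=2h$. It is supported in $\{x>1:m(x)\le2h\}$, and it solves \eqref{eq:varrho}. The positive part in \eqref{eq:Eh} then equals $\varrho(k^2)$ for $k<0$ and vanishes for $k>0$. Put $\rho_\pm(x)=\rho(\pm\sqrt x)/(2\sqrt x)$ for $x>0$, and $\rho_\pm(x)=0$ otherwise. We obtain
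\begin{equation}\label{eq:dE}
E(0)-E(h)=\int_0^\infty\varrho(x)D(x)\,dx,\qquad D=\rho_--R*(\rho_-+\rho_+).
\end{equation}

We avoid solving for $\varrho$ by a pairing argument, similar to the dilogarithm trick of \cite{KP}. On $\{\varrho>0\}$ we have $\varrho'=-m'+R*\varrho'$. Hence
\[
\int\varrho'(h-m+R*\varrho)=\int\varrho\varrho'=\int\varrho\,(-m'+R*\varrho').
\]
The terms with $R$ cancel, since $R$ is even. Also $\int\varrho'=2h$. Integrating by parts, we find
\begin{equation}\label{eq:pair}
\int\varrho\,(-m')=h^2 .
\end{equation}
The support of $\varrho$ recedes to $+\infty$ as $h\to0$. By \eqref{eq:dE} and \eqref{eq:pair}, it remains to show that $D(x)/(-m'(x))\to\chi/2$ as $x\to\infty$. From \eqref{eq:m} we have
\[
-m'(x)\sim\sqrt{\alpha/\pi}\,e^{-\alpha x}.
\]

Let $q=-U/2+i\Delta$ and $x_0=U^2/4-\Delta^2$, so that $q^2=x_0-iw$ and $\rho(k)=\frac1\pi\Im\frac1{k-q}$. For $x>0$,
\[
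\rho_-(x)-\rho_+(x)=a_1(x-x_0),\qquad \rho_-(x)+\rho_+(x)=\frac1{2\pi i\sqrt x}\Big(\frac q{x-q^2}-\frac{\bar q}{x-\bar q^2}\Big).
\]
The last expression continues to $\C\setminus(-\infty,0]$. It has poles at $x_0\pm iw$ with residues $\pm1/(2\pi i)$, and it is purely imaginary on the cut. Cauchy's formula therefore gives, for all real $x\neq0$,
\[
(\rho_-+\rho_+)(x)=a_1(x-x_0)+\Re\int_0^\infty\frac{\nu(y)\,dy}{x+i0+y},\qquad \nu(y)=-\frac1{\pi^2\sqrt y}\Im\frac q{y+q^2}.
\]
Convolution with $a_1$ replaces $i0$ by $iw$ in the last term. Using \eqref{eq:sinh} and $a_1-s*a_2=s$, we obtain for $x>0$
\[
D(x)=s(x-x_0)+\frac\alpha2\int_0^\infty\frac{\nu(y)\,dy}{\sinh\alpha(x+y)}.
\]
Hence
\[
\lim_{x\to\infty}\frac{D(x)}{-m'(x)}=\sqrt{\frac\alpha\pi}\Big(e^{\alpha x_0}+\pi\int_0^\infty\nu(y)e^{-\alpha y}dy\Big).
\]
Substituting $y=l^2$ and using $\frac{2q}{l^2+q^2}=\frac1{q+il}+\frac1{q-il}$, we see that this limit is $\chi/2$. Finally, \eqref{eq:TK} follows from the bound $|\Delta+l|\le\big((\Delta+l)^2+U^2/4\big)/U$. \qed

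\appendix

\section{Convergence lemmas}\label{sec:app}

We prove Lemmas \ref{lem:basic} and \ref{lem:est}. Both follow from one representation of $Z(V)$, in which the high frequencies of the bath are integrated out.

Let $V=F\otimes W$, where $F$ is the Fock space of modes $d_{a\sigma}$ on one or two sites and $W$ is finite dimensional. Let $L_\sigma=\sum_a\ell_ad_{a\sigma}$ and $\bar L_\sigma=\sum_a\ell_ad_{a\sigma}^\dagger$, and let $H=H_0+H_1$. Here
\[
H_0=\sum_{\sigma,a,b}\epsilon^\sigma_{ab}\big(d^\dagger_{a\sigma}d_{b\sigma}-\tfrac12\delta_{ab}\big),
\]
and $H_1(d)$ is an even normal ordered polynomial of degree at most four, with coefficients in $\operatorname{End}W$. Fix an integer $K\ge0$. We assume that
\[
G_0=(i\omega-\epsilon^\sigma)^{-1},\qquad G=\big(i\omega-\epsilon^\sigma+i\sgn(\omega)\ell\ell^{T}\big)^{-1}
\]
exist, the first for all $\omega\in\Omega$ and the second for $\omega\notin\Omega_K$.

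\begin{lemma}\label{lem:wick}
We have $Z(V)=N_KI_K$, where
\begin{align*}
N_K&=\lim_{M\to\infty}M^{-2\Delta/\pi}\prod_\sigma\prod_{\omega\in\Omega_M\setminus\Omega_K}\det(G_0G^{-1}),\\
I_K&=\E\Tr\mathcal T\exp\Big(-\int_0^1\Big[H_0+H_1(d+\psi)+\sum_\sigma(\bar\eta_\sigma L_\sigma+\bar L_\sigma\eta_\sigma)\Big]d\tau\Big).
\end{align*}
The fields $\eta$ and $\psi$ are independent. The covariance of $\eta$ is $-i\sgn\omega$ on $\Omega_K$, and that of $\psi$ is $G-G_0$ on $\Omega\setminus\Omega_K$.

Put $\vartheta^2=\sum_\sigma\sum_{\omega\notin\Omega_K}\|G-G_0\|$. Suppose that $\|e^{-\tau H}\|\le e^{\tau\Lambda}$ for $\tau\ge0$, and that $b$ bounds the coefficients of the nonconstant monomials of $H_1$. Then
\begin{equation}\label{eq:gram}
|I_K-\Tr e^{-H}|\le e^\Lambda\dim V\,\Big(\exp\big(Cb(\vartheta+\vartheta^4)+C|\ell|\sqrt K\big)-1\Big).
\end{equation}
\end{lemma}

\begin{proof}
Expand $Z_M(V)$ in $H_1$ and in the modes of the bath field that lie in $\Omega_K$. By Wick's theorem for $H_0$, the field $d$ is Gaussian with covariance $G_0$. The modes in $\Omega_M\setminus\Omega_K$ couple linearly to $d$. Integrating them out produces the determinants and replaces $G_0$ by $G$ at these frequencies. A Gaussian field with the new covariance is the sum of $d$ and an independent field $\psi$ with covariance $G-G_0$. The terms $\int\bar\eta\psi\,d\tau$ and $\int\bar\psi\eta\,d\tau$ vanish, because the frequencies are disjoint. This proves the formula at finite $M$.

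The covariance of $\psi$ is an inner product of two vectors of norm at most $\vartheta$. By Gram's inequality, a product of $j$ fields $\psi,\bar\psi$ has expectation at most $\vartheta^j$ in modulus. The same holds for $\eta$, with $C\sqrt K$ in place of $\vartheta$. The Dyson series around $H$ now gives \eqref{eq:gram}.

Since $\|G-G_0\|=O(\omega^{-2})$, the same bound justifies the limit $M\to\infty$ term by term. The limit $N_K$ exists by the product formula for the Gamma function.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
Take $H_0=0$ and $K>|\Delta|$ in Lemma \ref{lem:wick}. The series converge locally uniformly, so $Z$ and $A_\pm$ are entire.

For a finite bath, expand the ratio in \eqref{eq:defZ} in powers of $\imp$. Wick's theorem applies with covariance $(i\omega-\Sigma(\omega))^{-1}$. So the ratio equals
\[
\frac14\E\Tr\mathcal T\exp\Big(-\int_0^1\imp(d+\psi)\,d\tau\Big),
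\]
where $\psi$ has covariance $(i\omega-\Sigma)^{-1}-(i\omega)^{-1}$. This covariance is at most $|\Sigma(\omega)|/\omega^2$ in modulus, so it converges in $\ell^1$ in the wide band limit. By Gram's inequality the ratio converges to $I_0/4$, computed with $H_0=0$. Since $4N_0=Z_{00}(\Delta)$, the limit is $Z(p,q)/Z_{00}(\Delta)$.

The ratio is at least $e^{-\|\imp\|}$, so the limit is positive. Evenness follows from spin reversal and the particle--hole transformation, which preserve the limiting covariance. Since $Z$ is real for real $U$ and $\Delta>0$, the conjugation formula follows by analytic continuation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:est}]
We use Lemma \ref{lem:wick} with $H_0=-\sum_\sigma\mu_\sigma(n_\sigma-\frac12)$, so that $b\le C|U|$. For $\Re\Delta\ge-1$ we have
\begin{equation}\label{eq:Gdiff}
|G-G_0|\le\frac{C|\Delta|}{|\omega|(|\omega|+|\Delta|)}.
\end{equation}
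We also use the bound $|\varpi'(r)/\varpi(r)|\le C\log(2+|r|)$, valid for $\Im r\ge-1$.

In case (i) we have $|U|\le2|\Delta|$ and $|U\Delta|\le2w$. So the quantity $\delta=|U|\log^2(2+|\Delta|)$ is $O(\sqrt w)$, and it tends to zero as $|p|\to\infty$. Take $K=0$. By \eqref{eq:Gdiff}, $\vartheta^2\le C\log(2+|\Delta|)$. Hence \eqref{eq:gram} gives $I_0=\Tr e^{-\tw}+O(\delta)$. Moreover,
\[
N_0\Tr e^{-\tw}=[n]\,Z_0(\Delta)=[n]\,\varpi\Big(\frac{p+q}2\Big)^2=[n]\,\varpi(p)\varpi(q)(1+O(\delta)).
\]
This proves (i).

In case (ii), the numbers $|p-k|$, $|q+k|$ and $|\Delta|$ are at most $C\min(\sqrt w,w/k)$. Take $K=\lceil|U|\rceil$. Then $\vartheta^2\le C|\Delta|/K$, and so
\[
b\vartheta\le C\sqrt w,\qquad |\ell|\sqrt K\le Cw^{1/4},\qquad N_K=\exp O\big(|\Delta|\log(1+K)\big)=1+O(\sqrt w).
\]
The operator $H$ is normal, and its eigenvalues have imaginary parts $O(\sqrt w)$. So we may take for $\Lambda$ the largest real part of an eigenvalue of $-H$, and then $|\Tr e^{-H}|\ge\frac12e^\Lambda$. By \eqref{eq:gram},
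\[
Z(V)=(1+O(\varepsilon))\Tr e^{-H}.
\]
Put $c_\pm=2\cosh(\vs k\pm t)+2\cosh t'$. Since $U=2k+O(\sqrt w)$, formula \eqref{eq:atomic} gives
\[
T_n(p,q)=(1+O(\varepsilon))\,\frac{e^{nt}c_+-e^{-nt}c_-}{2\sinh t}.
\]
The reflection formula for the Gamma function gives $\varpi(k)\varpi(-k)=\sqrt{c_+c_-}$. Replacing $k$ by $p$, or $-k$ by $q$ or $-p$, changes this product by a factor $1+O(\sqrt w)$. By \eqref{eq:theta} we have $c_+/c_-=e^{2\theta t}$, and the first formula in (ii) follows. The second follows in the same way from $c_+-c_-=4\vs\sinh k\sinh t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} P.~W. Anderson, Localized magnetic states in metals, \emph{Phys. Rev.} 124 (1961), 41.

\bibitem{BLZ} V.~Bazhanov, S.~Lukyanov and A.~Zamolodchikov, Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz, \emph{Comm. Math. Phys.} 177 (1996), 381.

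\bibitem{Beisert} N.~Beisert, The analytic Bethe ansatz for a chain with centrally extended $su(2|2)$ symmetry, \emph{J. Stat. Mech.} (2007), P01017.

\bibitem{BGJ} G.~Benfatto, G.~Gallavotti and I.~Jauslin, Kondo effect in a fermionic hierarchical model, \emph{J. Stat. Phys.} 161 (2015), 1203.

\bibitem{Carmichael} H.~J. Carmichael, Quantum trajectory theory for cascaded open systems, \emph{Phys. Rev. Lett.} 70 (1993), 2273.

\bibitem{CCMT} A.~Cavagli\`a, M.~Cornagliotto, M.~Mattelliano and R.~Tateo, A Riemann--Hilbert formulation for the finite temperature Hubbard model, arXiv:1501.04651.

\bibitem{DLP} T.~C. Dorlas, J.~T. Lewis and J.~V. Pul\'e, The Yang--Yang thermodynamic formalism and large deviations, \emph{Comm. Math. Phys.} 124 (1989), 365.

\bibitem{FLS} P.~Fendley, F.~Lesage and H.~Saleur, A unified framework for the Kondo problem and for an impurity in a Luttinger liquid, \emph{J. Stat. Phys.} 85 (1996), 211.

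\bibitem{FTW} V.~M. Filyov, A.~M. Tsvelick and P.~B. Wiegmann, Equilibrium thermodynamics of the Anderson model, \emph{Phys. Lett. A} 89 (1982), 157.

\bibitem{GLW} D.~Gaiotto, J.~H. Lee and J.~Wu, Integrable Kondo problems, \emph{J. High Energy Phys.} 04 (2021), 268.

\bibitem{Gardiner} C.~W. Gardiner, Driving a quantum system with the output field from another driven quantum system, \emph{Phys. Rev. Lett.} 70 (1993), 2269.

\bibitem{Gohmann} F.~G\"ohmann, Bethe ansatz, arXiv:2309.02008.

\bibitem{GGKS} F.~G\"ohmann, S.~Goomanee, K.~K. Kozlowski and J.~Suzuki, Thermodynamics of the spin-1/2 Heisenberg--Ising chain at high temperatures: a rigorous approach, \emph{Comm. Math. Phys.} 377 (2020), 623.

\bibitem{Haldane} F.~D.~M. Haldane, Theory of the atomic limit of the Anderson model I, \emph{J. Phys. C} 11 (1978), 5015.

\bibitem{Hewson} A.~C. Hewson, \emph{The Kondo Problem to Heavy Fermions}, Cambridge University Press, 1993.

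\bibitem{KO} N.~Kawakami and A.~Okiji, Exact expression of the ground-state energy for the symmetric Anderson model, \emph{Phys. Lett. A} 86 (1981), 483.

\bibitem{KP} A.~Kl\"umper and P.~A. Pearce, Conformal weights of RSOS lattice models and their fusion hierarchies, \emph{Physica A} 183 (1992), 304.

\bibitem{KWW} H.~R. Krishna-murthy, J.~W. Wilkins and K.~G. Wilson, Renormalization-group approach to the Anderson model of dilute magnetic alloys I, \emph{Phys. Rev. B} 21 (1980), 1003.

\bibitem{LSW} Z.~Liu, A.~Saenz and D.~Wang, Integral formulas of ASEP and $q$-TAZRP on a ring, arXiv:1905.02987.

\bibitem{OK} A.~Okiji and N.~Kawakami, Thermodynamic properties of the Anderson model, \emph{Phys. Rev. Lett.} 50 (1983), 1157.

\bibitem{Salmhofer} M.~Salmhofer, \emph{Renormalization: An Introduction}, Springer, 1999.

\bibitem{TW} A.~M. Tsvelick and P.~B. Wiegmann, Exact results in the theory of magnetic alloys, \emph{Adv. Phys.} 32 (1983), 453.

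\bibitem{Wiegmann} P.~B. Wiegmann, Towards an exact solution of the Anderson model, \emph{Phys. Lett. A} 80 (1980), 163.

\bibitem{Yamada} K.~Yamada, Perturbation expansion for the Anderson Hamiltonian II, \emph{Prog. Theor. Phys.} 53 (1975), 970.

\bibitem{ZH} V.~Zlati\'c and B.~Horvati\'c, Series expansion for the symmetric Anderson Hamiltonian, \emph{Phys. Rev. B} 28 (1983), 6904.

\end{thebibliography}

\end{document}
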